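\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\XXX}{\mathcal{X}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dif}{dif}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\gap}{\vspace{5pt}}

\begin{document}

\title{The Galois action on postcritically finite polynomials\\ of prime degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
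\maketitle

\begin{abstract}
The absolute Galois group of $\Q$ acts faithfully on the set of all postcritically finite polynomials. We show that faithfulness fails on those of any one prime degree $p$. The reason is local: the fields of definition of these polynomials have uniformly bounded different at $p$, whatever the periods and preperiods of the critical points. The same holds, at a suitable prime, for unicritical polynomials of any fixed degree. For example, some automorphism of $\Qb$ sends $\sqrt2$ to $-\sqrt2$ and fixes every postcritically finite parameter in the Mandelbrot set. The main step is a uniform $p$-adic form of Thurston's infinitesimal rigidity.
\end{abstract}

\tableofcontents

\section{Introduction}

A complex polynomial of degree $d\geq2$ is \emph{postcritically finite} if each of its critical points has finite forward orbit. By Thurston's rigidity theorem \cite{DH2}, such a polynomial has algebraic coefficients once it is made monic and centered. The group $\Gal(\Qb/\Q)$ therefore permutes these polynomials, and with them the Hubbard trees that classify them.

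When all degrees are allowed, the arithmetic that arises is unrestricted. Pilgrim \cite{Pil} proved that the Galois action on conjugacy classes of postcritically finite polynomials is faithful. DeMarco, Koch and McMullen \cite{DKM} proved that every finite subset of $\mathbb{P}^1(\Qb)$ with at least two points is the postcritical set of a rational map. Both results rest on constructions from Belyi's theorem, which use maps of arbitrarily large degree.

Each single degree already contains infinitely many postcritically finite polynomials, so one may ask whether the action is faithful in a fixed degree. In degree two, the question is whether the centers and Misiurewicz points of the Mandelbrot set generate the field $\Qb$. We know of no earlier answer in any degree. In this work we show that the answer is negative in every prime degree, and for unicritical polynomials in every degree.
\gap

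\noindent{\bf The fields.} The following objects appear throughout.
\begin{enumerate}
\item $\PPP_d$ is the set of postcritically finite polynomials $z^d+a_{d-2}z^{d-2}+\dots+a_0$. The subset $\UUU_d$ consists of those of the form $z^d+c$. Thus $\UUU_2=\PPP_2$.
\item For $f\in\PPP_d$, the number field $\Q(f)$ is generated by the coefficients and the critical points of $f$.
\item For a Galois-stable set $\XXX$ of such polynomials, $K(\XXX)$ is generated by all the fields $\Q(f)$, $f\in\XXX$, together with all periodic points of these maps. It is a Galois extension of $\Q$.
\item For a finite extension $L$ of $\Q_p$, the number $\dif(L)$ is the valuation of the different of $L/\Q_p$, with the valuation normalized by $\ord(p)=1$.
\end{enumerate}

\noindent{\bf Main results.} The first result bounds ramification independently of the combinatorics of the map.

\begin{thm}\label{thm:different}
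Let $p$ be a prime, let $f\in\PPP_d$, and let $L$ be a completion of $\Q(f)$ at a place above $p$.
\begin{enumerate}
\item If $d=p$, then $\dif(L)\leq4p(p-1)$.
\item If $d=p=2$, then $\dif(L)\leq1$.
\item If $f\in\UUU_d$ and $p\mid d$, and if $p$ is odd or $4\mid d$, then $\dif(L)\leq\ord(d)+1$.
\end{enumerate}
\end{thm}

Its consequences, proved in \S\ref{sec:galois}, include the following.
\begin{itemize}
\item If $\XXX$ is a finite union of sets $\PPP_p$, with $p$ prime, and $\UUU_d$, with $d\geq2$, then $K(\XXX)\neq\Qb$. In particular, the Galois action on $\XXX$ is not faithful (Theorem \ref{thm:unfaithful}).
\item The field $K(\PPP_2)$ does not contain $\sqrt2$ (Theorem \ref{thm:sqrt2}).
\item For each number field $k$, only finitely many elements of $\PPP_p$ have their coefficients in the infinite cyclotomic extension $k(\mu_{p^\infty})$ (Corollary \ref{cor:finite}).
\end{itemize}

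Theorem \ref{thm:different} is deduced from a statement about deformations. Infinitesimal rigidity says that a first-order deformation of $f$ which preserves all critical orbit relations is trivial. We show that in degree $p$, a deformation which \emph{nearly} preserves them, in the $p$-adic sense, is \emph{nearly} trivial, with a constant depending only on $p$ (Theorem \ref{thm:uniform}).

We do not decide faithfulness for general polynomials of composite degree, or for rational maps of a fixed degree.
\gap

\noindent{\bf Earlier work.} Reduction modulo a prime dividing the degree was first used to prove transversality by Gleason, for quadratic polynomials with periodic critical point; see \cite{DH1}. Epstein \cite{Eps} proved that postcritically finite polynomials of degree a power of $p$ are $p$-integral, and extended Gleason's argument to those whose critical points are all periodic. There the Jacobian of the critical orbit relations is a unit, so no ramification occurs. Silverman \cite{Sil} treated cubic polynomials $3$-adically, including some cases of preperiod one. Arithmetic proofs of transversality in the unicritical family, with arbitrary preperiod, appear in \cite{DH1,Eps,HT,Buf}; the derivative computations in \S\ref{sec:uni} are of the same kind.

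Strictly preperiodic critical points do produce ramification. Already in degree two, the ramification index at $2$ is unbounded; see \cite{Gok}. What stays bounded is the different. Passing from a bound on a Jacobian to the vanishing of higher ramification groups is in the spirit of Fontaine's work on finite flat group schemes \cite{Fon}. The new ingredients are in \S\S\ref{sec:sep}--\ref{sec:uniform}, which handle several critical points with arbitrary multiplicities and orbit relations.
\gap

\noindent{\bf Conventions and notation.} Critical and periodic points are always finite points. We write $\ord$ and $|\cdot|$ for the valuation and absolute value on $\Qb_p$, and we put $\eps:=|p|<1$. The norm $\|h\|$ of a polynomial is the largest absolute value of its coefficients. The local degree of $f$ at $z$ is $e(z)$. We use the standard count of zeros by the Newton polygon: for a nonzero polynomial $\sum g_jt^j$ and $s>0$, the largest index maximizing $|g_j|s^j$ is the number of zeros in $|t|\leq s$, and the smallest is the number of zeros in $|t|<s$.

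\section{Jacobians and ramification}

This section collects two facts about local fields. Both are of a standard kind, and we include the short proofs.

\subsection{The different}

The first uses the trace formula for Bezoutians; compare \cite{SS}.

\begin{lemma}\label{lem:jacobian}
Let $L/\Q_p$ be finite, and let $x\in\OOO_L^N$ be a point whose coordinates generate $L$. Let $F_1,\dots,F_m\in\Z_p[X_1,\dots,X_N]$ vanish at $x$, and let $J$ be their $m\times N$ Jacobian matrix at $x$.
\begin{enumerate}
\item If $m=N$ and $\det J\neq0$, then $\dif(L)\leq\ord(\det J)$.
\item If $\|J\xi\|\geq\eps^a\|\xi\|$ for all $\xi\in L^N$, in the maximum norms, then $\dif(L)\leq aN$.
\end{enumerate}
\end{lemma}

\pf For (1), write $F_i(X)-F_i(Y)=\sum_jA_{ij}(X,Y)(X_j-Y_j)$ with $A_{ij}\in\Z_p[X,Y]$. Expand
\[ \Delta(X,Y):=\det(A_{ij})=\sum_lU_l(X)V_l(Y), \]
where the $U_l$ and $V_l$ have coefficients in $\Z_p$. Then $\Delta(x,x)=\det J$. If $\sigma:L\to\Qb_p$ is a $\Q_p$-embedding other than the inclusion, then $x-\sigma x$ is a nonzero vector in the kernel of $(A_{ij}(x,\sigma x))$, so $\Delta(x,\sigma x)=0$. Hence for every $b\in L$,
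\[ b\det J=\sum_\sigma\sigma(b)\,\Delta(x,\sigma x)=\sum_lU_l(x)\Tr_{L/\Q_p}\bigl(b\,V_l(x)\bigr). \]
When $b$ lies in the inverse different, the right side lies in $\OOO_L$. This proves (1).

Under the hypothesis of (2), the Smith normal form of $J$ over $\OOO_L$ has $N$ nonzero diagonal entries, each of valuation at most $a$. So some $N\times N$ minor of $J$ has valuation at most $aN$. Apply (1) to the corresponding $N$ polynomials.
\qed

\subsection{Ramification groups}

Let $\Gamma_p:=\Gal(\Qb_p/\Q_p)$, and let $\Gamma_p^u$, $u\geq0$, be its ramification groups in the upper numbering \cite[Ch.~IV]{Ser}. They lie in the inertia group. The image of $\Gamma_p^u$ in a finite quotient $G$ of $\Gamma_p$ is the ramification group $G^u$. For an integer $u\geq1$, the $p$-adic cyclotomic character $\chi$ satisfies
\begin{equation}\label{eq:cyclotomic}
\chi(\Gamma_p^u)=1+p^u\Z_p;
\end{equation}
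see \cite[Ch.~IV, \S4]{Ser}.

\begin{lemma}\label{lem:upper}
If $u\geq0$ and $u>2\dif(L)-1$, then $\Gamma_p^u$ fixes $L$ pointwise.
\end{lemma}

\pf Choose a finite Galois extension $M/\Q_p$ containing $L$, with group $G$, and let $H:=\Gal(M/L)$. Write $\OOO_M=\Z_p[y]$ and put $i(\tau):=\ord(\tau y-y)$ for $\tau\in G$. Then $i(\sigma\tau)\geq\min(i(\sigma),i(\tau))$. By the formula for the different and its transitivity \cite[Ch.~IV, \S1]{Ser},
\[ \dif(L)=\sum_{\tau\notin H}i(\tau). \]
By the formula for the Herbrand function \cite[Ch.~IV, \S3, Lemma 3]{Ser}, an element $\sigma$ lies in $G^u$ if and only if
\begin{equation}\label{eq:herbrand}
u+1\leq\sum_{\tau\in G}\min(i(\sigma),i(\tau)).
\end{equation}
Suppose $\sigma\notin H$. The terms with $\tau\notin H$ contribute at most $\dif(L)$. The terms with $\tau\in H$ contribute at most $\sum_{\tau\in H}i(\sigma\tau)\leq\dif(L)$, because $\sigma H$ is disjoint from $H$. So \eqref{eq:herbrand} fails, and $G^u\subset H$.
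\qed

\section{When $f$ is unicritical}\label{sec:uni}

Here we prove parts (2) and (3) of Theorem \ref{thm:different}. Let $f(z)=z^d+c$ be postcritically finite, with $c\in\Qb_p$ and $p\mid d$. Define $z_k\in\Z[T]$ by $z_0=0$ and $z_{k+1}=z_k^d+T$. Then
\[ z_k'\equiv1\pmod d\qquad(k\geq1). \]
The parameter $c$ is integral, since it is a root of a monic polynomial $z_l-z_k$ with $k<l$. Below, the $z_k$ and their derivatives are evaluated at $c$ unless the variable is shown.

If $0$ is periodic, then $z_n=0$ for some $n\geq1$, and $z_n'$ is a unit. Lemma \ref{lem:jacobian} gives $\dif(\Q_p(c))=0$.

Otherwise, the first repetition in the orbit of $0$ has the form $z_{m+1}=z_{n+1}$ with $1\leq m<n$ and $z_m\neq z_n$. Hence $z_m=\zeta z_n$, where $\zeta^d=1$ and $\zeta\neq1$.

Suppose first that $d=2$. Then $c$ is a root of $z_m(T)+z_n(T)$, whose derivative at $c$ is
\[ 2\,(1+z_{m-1}z_{m-1}'+z_{n-1}z_{n-1}'). \]
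Modulo the maximal ideal, $z_kz_k'\equiv z_k$ for all $k\geq0$. Also $z_{m-1}\equiv z_{n-1}$, because $z_{m-1}^2-z_{n-1}^2=2z_m$. So the derivative has valuation exactly $1$, and Lemma \ref{lem:jacobian} gives part (2).

Now suppose that $p$ is odd or $4\mid d$. The pair $(c,\zeta)$ is a common zero of $Z^d-1$ and $z_m(T)-Zz_n(T)$, with Jacobian determinant
\[ \pm\, d\,\zeta^{d-1}(z_m'-\zeta z_n'). \]
The last factor is congruent to $1-\zeta$ modulo $d$, and $\ord(1-\zeta)\leq1/(p-1)<\ord(d)$. So the determinant has valuation at most $\ord(d)+1$. By transitivity of the different and Lemma \ref{lem:jacobian},
\[ \dif(\Q_p(c))\leq\dif(\Q_p(c,\zeta))\leq\ord(d)+1. \]
This is part (3).
\qed

\noindent{\bf Example.} The polynomial $z^2+i$ is postcritically finite, and $\dif(\Q_2(i))=1$. So the bound in part (2) is attained.

\section{Separation of the critical orbits}\label{sec:sep}

In this section and the next, $f\in\Qb_p[z]$ is monic, centered and postcritically finite of degree $p$, with at least two distinct critical points. In particular $p\geq3$. Write
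\[ f'(z)=p\prod_{j=1}^{p-1}(z-c_j),\qquad\text{so that}\qquad\sum_jc_j=0. \]
Let $C$ be the set of critical points, and put
\[ P:=\bigcup_{n\geq1}f^{\circ n}(C),\qquad Q:=P\cup C. \]
Thus $f(Q)=P$. We will often use that $1,\dots,p-1$ are $p$-adic units.

\subsection{The radius of a fiber}

For $z\in\Qb_p$ and $s>0$, put
\[ m(z):=\max_j|z-c_j|>0,\qquad G_z(s):=\prod_{j=1}^{p-1}\max(s,|z-c_j|). \]
Expand $f(z+t)-f(z)=t^p+\sum_{k=1}^{p-1}b_kt^k$. The Gauss norm of $f'(z+t)$ at radius $s$ is multiplicative, so
\begin{equation}\label{eq:gauss}
\max\Bigl(\eps s^{p-1},\ \max_{1\leq k<p}|b_k|s^{k-1}\Bigr)=\eps\,G_z(s).
\end{equation}
The function $G_z(s)/s^{p-1}$ decreases strictly from $\infty$ to $1$ on $(0,m(z)]$, and equals $1$ afterwards. So there is a unique $r(z)>0$ with
\[ r(z)^{p-1}=\eps\,G_z(r(z)), \]
and $r(z)<m(z)$. For $s\leq m(z)$ we have $m(z)/s\leq G_z(s)/s^{p-1}\leq(m(z)/s)^{p-1}$. Therefore
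\begin{equation}\label{eq:rbounds}
\eps\,m(z)\leq r(z)\leq\kappa\,m(z),\qquad\text{where }\kappa:=\eps^{1/(p-1)}.
\end{equation}
From \eqref{eq:gauss}, applied at $s=|w-z|$ and at $s=r(z)$ respectively, we obtain
\begin{align}
|f(w)-f(z)|&=|w-z|^p&&\text{if }|w-z|>r(z),\label{eq:far}\\
|f(w)-f(z)|&\leq r(z)^{p-1}|w-z|&&\text{if }|w-z|\leq r(z).\label{eq:near}
\end{align}
In particular, the fiber of $f$ through $z$ lies in the closed disk of radius $r(z)$ about $z$. The function $r$ is constant on that disk, since $G_w(r(z))=G_z(r(z))$ there.

On smaller disks, a form of Rolle's theorem holds.

\begin{lemma}\label{lem:rolle}
Suppose $f(x)=f(y)$ and $0<|x-y|<r(x)$. Then there is a critical point $c$ with $|c-x|\leq|x-y|$ and $f(c)\neq f(x)$.
\end{lemma}

\pf Put $s:=|x-y|$ and expand $f$ at $x$. Since $\eps G_x(s)>s^{p-1}$, equation \eqref{eq:gauss} gives $\max_{k<p}|b_k|s^k>s^p$. Let $k<p$ be the largest index attaining this maximum. In the closed disk of radius $s$ about $x$, the polynomial $f-f(x)$ has $k$ zeros and $f'$ has $k-1$ zeros, counted with multiplicity. At least two of the zeros of $f-f(x)$ are distinct, so together they account for at most $k-2$ of the zeros of $f'$.
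\qed

\subsection{Distances in $Q$}

The next lemma is the prime degree case of Epstein's integrality theorem \cite{Eps}.

\begin{lemma}\label{lem:integral}
The set $Q$ lies in the closed unit disk, $f$ has integral coefficients, and $\|f'\|=\eps$.
\end{lemma}

\pf Let $D>0$ be the diameter of $Q$. For $z\in Q$ we have $r(z)<m(z)\leq D$. By \eqref{eq:far}, two points of $Q$ at distance $D$ have images at distance $D^p$. Since $f(Q)\subset Q$, it follows that $D\leq1$. Next, $(p-1)c_1=\sum_j(c_1-c_j)$, so $|c_1|\leq1$. Thus $Q$ lies in the unit disk, and $\|f'\|=\eps$. Integrating $f'$ shows that the nonconstant coefficients of $f$ are integral. So is the constant one, because $|f(c_1)|\leq1$.
\qed

The main result of this section says that the disk of radius $r(x)$ about a point $x\in Q$ meets $Q$ in a single fiber, whose points are mutually equidistant.

\begin{prop}\label{prop:separation}
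For $x\in Q$ we have $\eps^p\leq r(x)^{p-1}<1$. Moreover, for distinct $x,y\in Q$:
\begin{enumerate}
\item if $f(x)\neq f(y)$, then $|x-y|>r(x)$;
\item if $f(x)=f(y)$, then $|x-y|=r(x)$.
\end{enumerate}
\end{prop}

\pf By Lemma \ref{lem:integral}, $r(x)<m(x)\leq1$ for $x\in Q$. Let $R>0$ be the diameter of $C$, and choose $c,c'\in C$ at distance $R$. Note that $m(z)\geq R$ for every $z$, and that $m(c)=R$. By \eqref{eq:far},
\[ |f(c)-f(c')|=R^p. \]
So $P$ has at least two points. Let $\delta\leq R^p$ be the least distance between two of them.
\gap

\noindent{\bf Claim:} If $w,w'\in P$ and $|w-w'|=\delta$, then $\delta\geq r(w)\geq\eps\,m(w)$.
\gap

Suppose instead that $\delta<r(w)$. By \eqref{eq:near}, every point of the closed disk of radius $\delta$ about $w$ maps to a point at distance less than $\delta$ from $f(w)$. By minimality of $\delta$, all points of $Q$ in this disk map to $f(w)$. These include $w'$ and every critical point in the disk, contrary to Lemma \ref{lem:rolle}. With \eqref{eq:rbounds}, this proves the Claim.

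The Claim gives $\eps R\leq\delta\leq R^p$, so $R\geq\kappa$. Hence $r(x)\geq\eps R\geq\eps\kappa=\kappa^p$, which means that $r(x)^{p-1}\geq\eps^p$.

To prove (1), suppose that $f(x)\neq f(y)$ and $|x-y|\leq r(x)$. Then
\[ \eps R\leq\delta\leq|f(x)-f(y)|\leq r(x)^p\leq\kappa^pm(x)^p\leq\eps\kappa\leq\eps R, \]
so equality holds throughout. Thus $m(x)=1$, $R=\kappa<1$, and $\delta=\eps R=R^p$. Both pairs $f(x),f(y)$ and $f(c),f(c')$ are therefore at distance $\delta$. By the Claim, $m(f(x))\leq R$ and $m(f(c))\leq R$, so that $|f(x)-f(c)|\leq R<1$. On the other hand, $m(x)=1>R$ forces $|x-c|=1$, and then \eqref{eq:far} gives $|f(x)-f(c)|=1$. This is a contradiction.

To prove (2), note that $|x-y|\leq r(x)$ by \eqref{eq:far}. If the inequality were strict, the critical point supplied by Lemma \ref{lem:rolle} would violate (1).
\qed

\section{Uniform infinitesimal rigidity}\label{sec:uniform}

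We keep the hypotheses and notation of \S\ref{sec:sep}. A first-order deformation of the pair $(f,Q)$ consists of a variation $h$ of the polynomial and a velocity $v(z)$ for each $z\in Q$. The following definition measures how far it is from preserving the dynamics on $Q$ and the local degrees.

\begin{defn}
Let $\eta\geq0$. An \emph{$\eta$-deformation} is a pair $(h,v)$, where $h\in\Qb_p[z]$ has degree at most $p-1$ and $v:Q\to\Qb_p$ is a function, such that
\begin{align}
|h(z)+f'(z)v(z)-v(f(z))|&\leq\eta&&(z\in Q),\label{eq:def1}\\
|h^{(j)}(c)+f^{(j+1)}(c)v(c)|&\leq\eta&&(c\in C,\ 1\leq j<e(c)).\label{eq:def2}
\end{align}
\end{defn}

Conjugation by translations gives the \emph{trivial} deformations $(t(1-f'),t)$, for $t\in\Qb_p$. These are $0$-deformations.

\begin{thm}\label{thm:uniform}
For every $\eta$-deformation $(h,v)$ there is a $t\in\Qb_p$ such that
\[ \|h-t(1-f')\|\leq\eps^{-p}\eta\qquad\text{and}\qquad\max_Q|v-t|\leq\eps^{-2p}\eta. \]
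\end{thm}

The idea is to compare two estimates for a divided difference of $h$ along a fiber of $f$. The orbit relations make $p-1$ such divided differences small. Since $h'$ has at most $p-2$ zeros, one of them must be large relative to $\|h\|$.

\subsection{Proof of Theorem \ref{thm:uniform}}

Since $|f'(0)|<1$, we may subtract a trivial deformation and assume that $h(0)=0$. We then prove the estimates with $t=0$. Put
\[ H:=\|h\|=\|h'\|,\qquad M:=\max_P|v|. \]
For $w\in Q$ we have $|f'(w)v(w)|\leq\eps M$, because $f'$ vanishes on $Q\setminus P$. So \eqref{eq:def1} gives
\begin{equation}\label{eq:vh}
|v(f(w))-h(w)|\leq\max(\eps M,\eta)\qquad(w\in Q).
\end{equation}
As $f(Q)=P$, it follows that $M\leq\max(H,\eta)$.

The main task is to show that
\begin{equation}\label{eq:goal}
H\leq\eps^{-p}\eta.
\end{equation}
For this we may assume $H>\eta$. Then $h'\neq0$ and $M\leq H$.
\gap

\noindent{\bf Choosing a fiber.} For $z\in Q$, put
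\[ n(z):=\begin{cases}e(z)&\text{if }z\in P,\\ e(z)-1&\text{if }z\in Q\setminus P.\end{cases} \]
In both cases $n(z)\geq1$. For $y\in P$, let $T_y$ be the nonempty multiset in which each $z\in Q\cap f^{-1}(y)$ occurs $n(z)$ times. Since $\sum_{z\in Q}(e(z)-1)=p-1$, we have
\begin{equation}\label{eq:count}
\sum_{y\in P}(\#T_y-1)=p-1.
\end{equation}
Let $r_y$ be the common value of $r$ on $T_y$, and let $\rho_y$ be the distance from $T_y$ to the rest of $Q$. By Lemma \ref{lem:integral} and Proposition \ref{prop:separation},
\[ r_y<\rho_y\leq1, \]
and distinct points of $T_y$ are at distance exactly $r_y$. Let $D_y$ be the open disk of radius $\rho_y$ containing $T_y$. These disks are pairwise disjoint.

The polynomial $h'$ has at most $p-2$ zeros. By \eqref{eq:count}, some $D_y$ contains fewer than $\#T_y-1$ of them, counted with multiplicity. Fix such a $y$, call the number of zeros $k-1$, and write $r:=r_y$ and $\rho:=\rho_y$. Since $1\leq k\leq\#T_y-1$, we can choose a submultiset $z_0,\dots,z_k$ of $T_y$. Put
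\[ W(X):=\prod_{i=0}^k(X-z_i),\qquad\Lambda:=\sum_{W(z)=0}\Res_z\frac{h(X)}{W(X)}\,dX, \]
where the sum runs over the distinct zeros of $W$. Thus $\Lambda$ is the divided difference of $h$ at $z_0,\dots,z_k$.
\gap

\noindent{\bf The lower bound.} Write $h(X)=\sum_j\beta_j(X-z_0)^j$. Since $|z_0|\leq1$, we have $H=\max_{j\geq1}|\beta_j|$. Since $h'$ has exactly $k-1$ zeros in $D_y$, the index $k$ maximizes $|\beta_j|\rho^j$ among $j\geq1$. In particular $|\beta_k|\rho^k\geq H\rho^{p-1}$. Now
\[ \Lambda=\beta_k+\sum_{j>k}\beta_j\,S_{j-k}(z_1-z_0,\dots,z_k-z_0), \]
where $S_l$ is the complete homogeneous symmetric polynomial of degree $l$. The $j$th term of the sum has absolute value at most
\[ |\beta_j|r^{j-k}\leq|\beta_k|(r/\rho)^{j-k}<|\beta_k|. \]
Therefore
\begin{equation}\label{eq:lower}
|\Lambda|=|\beta_k|\geq\rho^{p-1-k}H.
\end{equation}

\noindent{\bf The upper bound.} Let $z$ be a zero of $W$, of multiplicity $\mu\leq n(z)$. The other zeros of $W$ are at distance exactly $r$ from $z$. Expanding $1/W$ at $z$, we find that every polynomial $g=\sum g_j(X-z)^j$ satisfies
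\begin{equation}\label{eq:residue}
\Bigl|\Res_z\frac gW\,dX\Bigr|\leq\max_{0\leq j<\mu}|g_j|\,r^{j-k}.
\end{equation}
Apply this to $g=h-v(y)+v(z)f'$. By \eqref{eq:def1} and \eqref{eq:def2}, its Taylor coefficients at $z$ of order less than $e(z)$ have absolute value at most $\eta$. So this residue is at most $\eta r^{-k}$ in absolute value.

Now sum over the zeros of $W$. The constant $v(y)$ contributes nothing, because $\deg W\geq2$. If $z\notin P$, then $\mu\leq e(z)-1$, so $f'/W$ has no pole at $z$. We obtain
\begin{equation}\label{eq:upper}
|\Lambda+\Sigma|\leq\eta r^{-k},\qquad\text{where}\quad\Sigma:=\sum_{\substack{W(z)=0\\ z\in P}}v(z)\Res_z\frac{f'}{W}\,dX.
\end{equation}
We next show that
\begin{equation}\label{eq:strict}
|\Sigma|<\rho^{p-1-k}H.
\end{equation}

Suppose first that $k\leq p-2$. The Gauss norm of $f'$ at radius $r$ about a point $z$ of $T_y$ is $\eps G_z(r)=r^{p-1}$. So \eqref{eq:residue} gives $|\Sigma|\leq r^{p-1-k}M$. As $r<\rho$ and $M\leq H$, inequality \eqref{eq:strict} follows.

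Suppose instead that $k=p-1$. Then $\#T_y=p$, so the whole fiber $f^{-1}(y)$ lies in $P$, and $W=f-y$. Hence
\[ \Sigma=\sum_{f(z)=y}e(z)v(z)=p\,v(z_0)+\sum_{f(z)=y}e(z)\bigl(v(z)-v(z_0)\bigr). \]
The first term has absolute value at most $\eps H$. For the others, write $z=f(w)$ and $z_0=f(w_0)$ with $w,w_0\in Q$. Since $|z-z_0|<1$, equation \eqref{eq:far} shows that $|w-w_0|<1$. By \eqref{eq:vh},
\[ |v(z)-v(z_0)|\leq\max\bigl(|w-w_0|H,\ \eps H,\ \eta\bigr)<H. \]
So \eqref{eq:strict} holds in this case too.
\gap

\noindent{\bf Conclusion.} By \eqref{eq:lower} and \eqref{eq:strict}, $|\Lambda+\Sigma|=|\Lambda|\geq\rho^{p-1-k}H$. Then \eqref{eq:upper} and Proposition \ref{prop:separation} give
\[ H\leq\eta\,r^{-k}\rho^{-(p-1-k)}\leq\eta\,r^{-(p-1)}\leq\eps^{-p}\eta. \]
This proves \eqref{eq:goal}. It also shows that $M\leq\eps^{-p}\eta$.

It remains to bound $v(c)$ for $c\in Q\setminus P$. Let $e:=e(c)$. By Proposition \ref{prop:separation}, every other critical point is at distance at least $r(c)$ from $c$, so
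\[ |f^{(e)}(c)|=\eps\prod_{c_j\neq c}|c-c_j|\geq\eps\,G_c(r(c))=r(c)^{p-1}\geq\eps^p. \]
Now \eqref{eq:def2} with $j=e-1$ gives $|v(c)|\leq\eps^{-p}\max(H,\eta)\leq\eps^{-2p}\eta$.
\qed

\noindent{\bf Remark:} Taking $\eta=0$ gives an algebraic proof of infinitesimal rigidity for these polynomials, with no restriction on preperiods or multiplicities. Over the complex numbers, this rigidity is a consequence of the contraction of Thurston's pullback map \cite{DH2}.

\subsection{Proof of Theorem \ref{thm:different}}

Parts (2) and (3) were proved in \S\ref{sec:uni}, and they imply part (1) when $f$ is unicritical. So embed $\Q(f)$ in $\Qb_p$ by the given place, and suppose that $f$ is as in \S\ref{sec:sep}.

Introduce variables $A_0,\dots,A_{p-2}$, and a variable $X_c$ for each $c\in C$. Their number is $N\leq2(p-1)$. Put
\[ F(Z):=Z^p+A_{p-2}Z^{p-2}+\dots+A_0. \]
For each $z\in Q\setminus C$, choose $c\in C$ and $n\geq1$ with $z=f^{\circ n}(c)$, and define the polynomial $X_z:=F^{\circ n}(X_c)$. Consider the finitely many polynomials
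\[ F(X_z)-X_{f(z)}\quad(z\in Q),\qquad F^{(j)}(X_c)\quad(c\in C,\ 1\leq j<e(c)). \]
They have integer coefficients, and they vanish at the point $x$ formed by the coefficients and critical points of $f$. The coordinates of $x$ generate $L$, and they are integral by Lemma \ref{lem:integral}. Let $J$ be the Jacobian matrix at $x$.

Given $\xi\in L^N$, let $h$ and $v(z)$ be the derivatives of $F$ and $X_z$ at $x$ in the direction $\xi$. By the chain rule, $(h,v)$ is an $\eta$-deformation with $\eta:=\|J\xi\|$. Let $t$ be given by Theorem \ref{thm:uniform}. Since $\deg h\leq p-2$, the coefficient of $z^{p-1}$ in $h-t(1-f')$ is $pt$. So $|t|\leq\eps^{-p-1}\eta$. The coordinates of $\xi$ are the coefficients of $h$ and the numbers $v(c)$, and therefore
\[ \|\xi\|\leq\eps^{-2p}\|J\xi\|. \]
Lemma \ref{lem:jacobian}(2) now gives $\dif(L)\leq2pN\leq4p(p-1)$.
\qed

\section{Failure of faithfulness}\label{sec:galois}

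For each prime $p$, fix an embedding $\Qb\subset\Qb_p$. It identifies $\Gamma_p$ with a subgroup of $\Gal(\Qb/\Q)$. We attach a prime $p$ and an integer $B$ to each of our families, as follows.
\begin{itemize}
\item For $\XXX=\PPP_2=\UUU_2$, take $p=2$ and $B=1$.
\item For $\XXX=\PPP_p$ with $p$ an odd prime, take $B=4p(p-1)$.
\item For $\XXX=\UUU_d$ with $d\geq3$, take $p$ to be the largest prime factor of $d$, and $B=\ord(d)+1$. Note that $p$ is odd or $4\mid d$.
\end{itemize}

\begin{prop}\label{prop:fixed}
In each of these cases, $\Gamma_p^u$ fixes $K(\XXX)$ pointwise for every $u>2B-1$.
\end{prop}

\pf Let $f\in\XXX$, and let $L$ be the closure of $\Q(f)$ in $\Qb_p$. By Theorem \ref{thm:different} and Lemma \ref{lem:upper}, $\Gamma_p^u$ fixes $L$. Since it lies in the inertia group, it also fixes every unramified extension of $L$.

The polynomial $f$ is monic and integral, and $f'$ vanishes modulo $p$. So the reduction of $f^{\circ n}(z)-z$ has derivative $-1$, and is separable. By Hensel's lemma, each periodic point of $f$ lies in an unramified extension of $L$.
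\qed

\begin{thm}\label{thm:unfaithful}
Let $\XXX$ be a finite union of sets $\PPP_p$, with $p$ prime, and $\UUU_d$, with $d\geq2$. Then $K(\XXX)\neq\Qb$. Thus some nontrivial element of $\Gal(\Qb/\Q)$ fixes every polynomial in $\XXX$, together with all of its critical and periodic points.

Moreover, $K(\PPP_p)$ contains no root of unity of order $p^n$ with $n>8p(p-1)$.
\end{thm}

\pf Consider a single family first. By Proposition \ref{prop:fixed}, $\Gamma_p^{2B}$ fixes $K(\XXX)$. By \eqref{eq:cyclotomic}, this group moves every root of unity of order $p^n$ with $n>2B$. So $K(\XXX)\neq\Qb$, and the last assertion follows as well.

For finite unions we use a theorem of Haran and Jarden \cite{HJ}: if $M_1$ and $M_2$ are Galois extensions of a Hilbertian field and neither contains the other, then $M_1M_2$ is Hilbertian. The field $\Q$ is Hilbertian and $\Qb$ is not. Hence the compositum of two Galois extensions of $\Q$, both different from $\Qb$, is again different from $\Qb$. The result follows by induction.
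\qed

In degree two the obstruction is already visible in quadratic fields.

\begin{thm}\label{thm:sqrt2}
Let $a$ be an integer with $a\equiv2\pmod4$. Then $\sqrt a\notin K(\PPP_2)$. In particular, there is an automorphism of $\Qb$ that sends $\sqrt2$ to $-\sqrt2$ and fixes every $c$ for which $z^2+c$ is postcritically finite.
\end{thm}

\pf The ring of integers of $\Q_2(\sqrt a)$ is $\Z_2[\sqrt a]$. Its nontrivial automorphism $\sigma$ has $i(\sigma)=\ord(2\sqrt a)=3/2$, so the right side of \eqref{eq:herbrand} equals $3$. Hence $\sigma$ is the restriction of an element of $\Gamma_2^2$. That element fixes $K(\PPP_2)$, by Proposition \ref{prop:fixed}.
\qed

Finally, bounded ramification combines with bounded height. Ingram \cite{Ing} proved that in each degree there are only finitely many conjugacy classes of postcritically finite polynomials with coefficients in a given number field.

\begin{cor}\label{cor:finite}
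Let $p$ be a prime and $k$ a number field. Only finitely many $f\in\PPP_p$ have all their coefficients in $k(\mu_{p^\infty})$.
\end{cor}

\pf The group $S:=\Gamma_p^{2B}\cap\Gal(\Qb/k)$ is closed and of finite index in $\Gamma_p^{2B}$. By \eqref{eq:cyclotomic}, $\chi(S)$ is open in $\Z_p^\times$. So the subfield $k'$ of $k(\mu_{p^\infty})$ fixed by $S$ is a number field. By Proposition \ref{prop:fixed}, each $f$ in question has its coefficients in $k'$. Now apply Ingram's theorem, noting that a conjugacy class contains at most $p-1$ monic centered polynomials.
\qed

\end{document}
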